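\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Mass-critical NLS with potentials of quadratic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mass-critical nonlinear Schr\"odinger equation
\[
i\partial_t u=\bigl[\tfrac12(-i\nabla-A(t,x))^2+V(t,x)\bigr]u\pm|u|^{4/d}u,\qquad u(0)\in L^2(\R^d),
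\]
is globally wellposed in every dimension, for all data in the defocusing case and below the mass of the ground state in the focusing case. The potentials are arbitrary within the class of Fujiwara and Yajima; in particular $V$ may grow quadratically and have either sign. This is the large data theory sought by Jao, Killip, and Visan, and it is new even for the anisotropic harmonic oscillator.

The main step is an inverse Strichartz theorem at $L^2$ regularity for all such Hamiltonians. Its proof uses no bilinear restriction estimates. We deduce it from a refinement of the dispersive estimate, obtained by counting rectangles of classical velocities.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We study the mass-critical Schr\"odinger equation in an external electromagnetic field,
\begin{equation}\label{e:nls}
\left\{\begin{array}{l}
i\partial_t u=H(t)u+\mu|u|^{\frac4d}u,\qquad H(t)=\tfrac12\bigl(-i\nabla-A(t,x)\bigr)^2+V(t,x),\\[2mm]
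u(0)=u_0\in L^2(\R^d).
\end{array}\right.
\end{equation}
Here $d\ge1$, and $\mu=1$ (\emph{defocusing}) or $\mu=-1$ (\emph{focusing}). The flow conserves the mass $M(u)=\|u(t)\|_{L^2}^2$.

The potentials are real and smooth in $x$, with each $\partial_x^\alpha V$ continuous and each $\partial_x^\alpha A$ of class $C^1$ in $(t,x)$. Let $B_{jk}=\partial_jA_k-\partial_kA_j$. We assume that on every compact time interval there are constants $C_\alpha$ and $\eps_\alpha>0$ for which
\begin{gather}
|\partial_x^\alpha V|\le C_\alpha\quad\text{for }|\alpha|\ge2,\label{e:hypV}\\
|\partial_x^\alpha A|+|\partial_x^\alpha\partial_tA|\le C_\alpha,\qquad
|\partial_x^\alpha B|\le C_\alpha(1+|x|)^{-1-\eps_\alpha}\quad\text{for }|\alpha|\ge1.\label{e:hypA}
\end{gather}
These are the hypotheses under which Fujiwara \cite{F79,F80} and Yajima \cite{Y91} constructed the fundamental solution. They impose no sign, coercivity, or symmetry. For $d=2$ they include the Gross--Pitaevskii equation with an anisotropic, rotating, or time-dependent trap.

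A solution concentrated at a small length scale feels the fields only through the classical motion of its center. Apart from this motion it is governed by the scale-invariant equation
\begin{equation}\label{e:free}
i\partial_t v=-\tfrac12\Delta v+\mu|v|^{\frac4d}v.
\end{equation}
Throughout the paper we write
\[
q=\frac{2(d+2)}{d},\qquad S_I(u)=\int_I\int_{\R^d}|u(t,x)|^q\,dx\,dt,
\]
and $Q$ denotes the ground state, that is, the positive radial $H^1$ solution of $\frac12\Delta Q+Q^{1+4/d}=Q$. The large data problem for \eqref{e:free} was solved by Dodson, following work on radial data in \cite{TVZ,KTV,KVZ08}.

\begin{thm}[Dodson \cite{D3,D2,D1,Df}]\label{t:dodson}
Let $\phi\in L^2(\R^d)$, with $M(\phi)<M(Q)$ if $\mu=-1$. Then the solution of \eqref{e:free} with $v(0)=\phi$ is global, and $S_\R(v)<\infty$.
\end{thm}

Jao \cite{J16,J18}, extending Killip--Visan--Zhang \cite{KVZ09}, showed that global wellposedness of the \emph{energy}-critical equation survives the addition of a potential of quadratic growth. Jao, Killip, and Visan \cite{JKV} then set the goal of doing the same for the mass-critical equation. Our main result achieves this.

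\begin{thm}\label{t:main}
Assume \eqref{e:hypV} and \eqref{e:hypA}. Let $M<\infty$, with $M<M(Q)$ if $\mu=-1$. For every $u_0\in L^2(\R^d)$ with $M(u_0)\le M$, equation \eqref{e:nls} has a unique global solution $u\in C_tL^2_x\cap L^q_{t,\mathrm{loc}}L^q_x$. For every compact interval $I$,
\begin{equation}\label{e:bound}
S_I(u)\le C(A,V,I,M).
\end{equation}
\end{thm}

The restriction to compact intervals is necessary, since $H$ may have eigenvalues. The threshold $M(Q)$ in \eqref{e:bound} is optimal for every choice of potentials. The theorem also extends to potentials with Coulomb singularities, or with merely bounded Hessian. Both of these facts are proved at the end of Section~\ref{s:blowup}.

For focusing solutions of arbitrary mass, we show that a singularity requires at least the mass of the ground state. For \eqref{e:free}, results of this kind go back to \cite{B98,Ke,BV,KTV}.

\begin{thm}\label{t:conc}
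Let $\mu=-1$, and let $u$ be a solution of \eqref{e:nls} whose maximal forward time of existence $T$ is finite. Then there are $t_n\to T$ and $x_n\in\R^d$ such that for every sequence $R_n\to\infty$,
\[
\liminf_{n\to\infty}\int_{|x-x_n|\le R_n\sqrt{T-t_n}}|u(t_n,x)|^2\,dx\ge M(Q).
\]
\end{thm}

Let us describe what was known. For data in $H^1\cap|x|^{-1}L^2$ the equation is subcritical, and global solutions can be obtained from energy estimates; see Oh \cite{Oh} and Carles \cite{C11}. Such arguments give no bound in terms of the mass alone. For isotropic quadratic potentials, the lens transform \cite{C02} converts \eqref{e:nls} into \eqref{e:free}. As is pointed out in \cite{JKV}, this device is lost as soon as the trap has two different frequencies. To our knowledge, Theorem~\ref{t:main} was open already for the defocusing cubic equation on $\R^2$ with $A=0$ and $V=x_1^2+2x_2^2$.

The principal obstacle has been linear. At $L^2$ regularity a bubble of concentration may move with any velocity, so Littlewood--Paley theory cannot locate it. For the free particle one uses Fourier restriction theory instead \cite{B98,MVV,MV,CK,BV}, and in dimensions $d\ge3$ Tao's bilinear theorem \cite{T03}.

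With a potential, Jao, Killip, and Visan \cite{JKV} proved an inverse Strichartz theorem for $d=1$, under additional hypotheses that include decay of $\partial_x^3V$. Jao \cite{J20} reduced the case $d\ge2$ to bilinear restriction estimates for the perturbed flow, and established these for a narrower class of operators which contains the harmonic oscillators. See Schippa--Tataru \cite{ST} for more recent bilinear estimates with variable coefficients.

We prove the inverse theorem in general, by another method. Let $\psi(x)=\pi^{-d/4}e^{-|x|^2/2}$, and set
\begin{gather*}
\psi_{\lambda,x_0,\xi_0}(x)=\lambda^{-\frac d2}e^{i\xi_0\cdot(x-x_0)}\psi\bigl(\tfrac{x-x_0}{\lambda}\bigr),\\
[u]_I=\sup\bigl\{|\langle u(t),\psi_{\lambda,x_0,\xi_0}\rangle|:\ x_0,\xi_0\in\R^d,\ \lambda>0,\ [t,t+\lambda^2]\subset I\bigr\}.
\end{gather*}

\begin{thm}[Inverse Strichartz]\label{t:inv}
There is $\theta=\theta(d)\in(0,1)$ with the following property. Assume \eqref{e:hypV} and \eqref{e:hypA}, and let $I\subset I_0$ be compact intervals. If $u\in C(I;L^2)$ solves $(i\partial_t-H)u=f$ with $f\in L^{q'}(I\times\R^d)$, then
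\[
\|u\|_{L^q(I\times\R^d)}\le C(A,V,I_0)\,[u]_I^{\theta}\,\bigl(\|u\|_{L^\infty_tL^2_x}+\|f\|_{L^{q'}_{t,x}}\bigr)^{1-\theta}.
\]
\end{thm}

The proofs have four ingredients.

\begin{itemize}
\item \textbf{A refined dispersive estimate.} The linear flow maps $L^1\cap L^2$ into $L^4$. We show that after averaging in time this bound improves by a power, unless the data concentrate on a unit cube. Four waves interact only when their velocities nearly form a rectangle. Many rectangles force concentration near a hyperplane, and an induction on dimension ends at a point.

Expanding an $L^4$ norm and integrating by parts along trajectories is the approach of \cite{JKV} for $d=1$, and rectangles are familiar from the periodic problem \cite{B93}. The $L^4$ norm is not controlled by the mass when $d\ge3$. We can use it in every dimension because our data also lie in $L^1$.

\item \textbf{Duality.} We apply the $TT^*$ argument three times, to find a length scale, a position, and a frequency. The first application is taken from \cite{JKV}. In the second, the refined dispersive estimate is applied to a level set of the solution, which does belong to $L^1$.

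\item \textbf{Scaling limits.} In coordinates that follow a classical trajectory, the rescaled propagator converges to the free one, however fast the trajectory moves. As in \cite{J18}, this is read off from the fundamental solution.

\item \textbf{Induction on mass.} In the manner of Bourgain \cite{B99}, we remove one bubble at a time from a sequence of solutions with diverging spacetime norms. Each removal costs a definite amount of mass, so we must eventually meet a bubble to which Theorem~\ref{t:dodson} does not apply.
\end{itemize}

\subsection*{Outline of paper}
Sections~\ref{s:prelim} and \ref{s:local} contain the linear estimates and the perturbation theory that we need. The refined dispersive estimate is proved in Section~\ref{s:disp}. In Section~\ref{s:cc} we deduce Theorem~\ref{t:inv} and study the scaling limits. Section~\ref{s:remove} shows that a concentrated bubble decouples from the rest of a nonlinear solution, and Section~\ref{s:blowup} completes the proofs of Theorems~\ref{t:main} and \ref{t:conc}.

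\section{Preliminaries}\label{s:prelim}

\subsection{Notation and basic estimates}
Fix a compact interval $I_0$. All times under consideration lie within distance $1$ of $I_0$. The constant implicit in $X\lesssim Y$ may depend on $d$, $I_0$, $A$, and $V$. We abbreviate $\|\cdot\|_{L^p(\R^d)}$ to $\|\cdot\|_p$ and $L^p(I\times\R^d)$ to $L^p(I)$, and we write
\[
\langle x\rangle=(1+|x|^2)^{1/2},\qquad F(u)=\mu|u|^{4/d}u,\qquad \square_y=y+[0,1)^d\quad(y\in\Z^d).
\]
Evolution equations are understood in Duhamel form. A \emph{trajectory} $(X(t),\Xi(t))$ is a solution of Hamilton's equations for
\[
h(t,x,\xi)=\tfrac12|\xi-A(t,x)|^2+V(t,x).
\]

\begin{thm}[{Fujiwara \cite{F79,F80}, Yajima \cite{Y91}; see \cite[Theorem 2.1]{Y16}}]\label{t:kernel}
The equation $i\partial_tu=H(t)u$ generates a unitary propagator $U(t,s)$ on $L^2$. There is $\delta_0\in(0,\frac13]$ such that for $0<|t-s|\le3\delta_0$,
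\[
U(t,s)g(x)=\frac1{(2\pi i(t-s))^{d/2}}\int_{\R^d}e^{iS(t,s,x,y)}a(t,s,x,y)g(y)\,dy.
\]
Here $S$ is the action of the unique trajectory with $X(s)=y$ and $X(t)=x$. The functions $S$ and $a$, and all their derivatives in $(x,y)$, are $C^1$ in $(t,s,x,y)$. Moreover
\begin{gather}
S=\frac{|x-y|^2}{2(t-s)}+\omega,\qquad|\partial_{x,y}^\alpha\omega|\le C_\alpha\quad\text{for }|\alpha|\ge2,\label{e:phase}\\
|\partial^\alpha_{x,y}(a-1)|\le C_\alpha|t-s|\quad\text{for all }\alpha.\label{e:amp}
\end{gather}
\end{thm}

We use the classical identities for the action. It solves the Hamilton--Jacobi equation
\begin{equation}\label{e:HJ}
\partial_tS+\tfrac12|\nabla_xS-A|^2+V=0.
\end{equation}
If $(X,\Xi)$ is a trajectory and $\dot\sigma=\Xi\cdot\dot X-h(t,X,\Xi)$, then at $(x,y)=(X(t),X(s))$ we have
\begin{equation}\label{e:gen}
S=\sigma(t)-\sigma(s),\qquad\nabla_xS=\Xi(t),\qquad\nabla_yS=-\Xi(s).
\end{equation}

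\begin{thm}[Asada--Fujiwara \cite{AF}]\label{t:AF}
Let $\Phi(x,y)$ be real and smooth, with bounded derivatives of all orders $\ge2$ and with $|\det\nabla^2_{xy}\Phi|\ge c>0$. Let $b(x,y)$ be bounded together with all its derivatives. Then the operator with kernel $e^{i\Phi}b$ is bounded on $L^2(\R^d)$. Its norm is controlled by $c$ and finitely many of these bounds.
\end{thm}

Theorem~\ref{t:kernel} and interpolation give, for $0<|t-s|\le3\delta_0$,
\begin{equation}\label{e:disp}
\|U(t,s)g\|_\infty\lesssim|t-s|^{-\frac d2}\|g\|_1,\qquad
\|U(t,s)g\|_q\lesssim|t-s|^{-\frac2q}\|g\|_{q'}.
\end{equation}
Call $(p,r)$ \emph{admissible} if $\frac2p+\frac dr=\frac d2$, $2<p\le\infty$, and $r<\infty$. The pair $(q,q)$ is admissible.

\begin{lma}[Strichartz \cite{Y91,KT}]\label{l:str}
Let $(p,r)$ and $(\tilde p,\tilde r)$ be admissible. If $(i\partial_t-H)u=f$ on an interval $I\ni t_0$ with $|I|\le\delta_0$, then
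\[
\|u\|_{L^p_tL^r_x}\lesssim\|u(t_0)\|_2+\|f\|_{L^{\tilde p'}_tL^{\tilde r'}_x}.
\]
\end{lma}

The next observation is the one that underlies the Christ--Kiselev lemma \cite{ChK}.

\begin{lma}\label{l:pieces}
Let $(i\partial_t-H)u=f$ on a compact interval $I$ with $|I|\le\delta_0$. For each integer $K\ge1$ there is a partition of $I$ into intervals $J_1,\dots,J_K$, with left endpoints $t_1,\dots,t_K$, such that
\[
\Bigl\|u-\sum_{k=1}^K1_{J_k}(t)\,U(t,t_k)u(t_k)\Bigr\|_{L^q(I)}\lesssim K^{-\frac2{d+2}}\|f\|_{L^{q'}(I)}.
\]
\end{lma}

\begin{proof}
Choose the $J_k$ so that $\|f\|_{L^{q'}(J_k)}=K^{-1/q'}\|f\|_{L^{q'}(I)}$. Apply Lemma~\ref{l:str} to the Duhamel integral on each $J_k$, and sum the $q$-th powers. This gives the factor $K^{1/q-1/q'}=K^{-2/(d+2)}$.
\end{proof}

\subsection{Rescaling}\label{s:rescale}
Let $t_0\in I_0$ and $0<\lambda^2\le\delta_0$. The map $u\mapsto\lambda^{d/2}u(t_0+\lambda^2t,\lambda x)$ preserves all admissible norms. It replaces $A$ and $V$ by $\lambda A(t_0+\lambda^2t,\lambda x)$ and $\lambda^2V(t_0+\lambda^2t,\lambda x)$, and it preserves the $L^{q'}$ norm of the forcing term.

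We call a Hamiltonian obtained from $H$ in this way \emph{normalized}, and keep the letters $A,V,U,S,\omega$ for it. Its action is the original action evaluated at $(t_0+\lambda^2t,t_0+\lambda^2s,\lambda x,\lambda y)$. Hence Theorem~\ref{t:kernel} holds for $0<|t-s|\le3$ uniformly over normalized Hamiltonians, and the constants in \eqref{e:phase} gain a factor $\lambda^2\le\delta_0$. The spatial derivatives of $A$ of positive order remain uniformly bounded. We shrink $\delta_0$ so that every normalized Hamiltonian satisfies, in operator norm,
\begin{equation}\label{e:small}
\|\nabla^2_{xy}\omega\|\le\gamma/3,\qquad\gamma:=10^{-d-1}.
\end{equation}

\section{Local theory}\label{s:local}

Since $(1+\frac4d)q'=q$, the nonlinearity maps $L^q$ to $L^{q'}$ and is Lipschitz on bounded sets. The contraction argument of Cazenave and Weissler \cite{CW} uses only this fact and Lemma~\ref{l:str}, so it gives the following.

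\begin{prop}[Local wellposedness]\label{p:lwp}
For each $t_0$ and each $u(t_0)\in L^2$, equation \eqref{e:nls} has a unique maximal solution in $C_tL^2_x\cap L^q_{t,\mathrm{loc}}L^q_x$. It depends continuously on the data and conserves mass. If an endpoint of its lifespan is finite, then $S_J(u)=\infty$ for the interval $J$ between $t_0$ and that endpoint.
\end{prop}

It will matter that the error in the next statement is measured only in $L^q$.

\begin{prop}[Stability]\label{p:stab}
Let $I\ni t_0$ be a compact interval with $|I|\le\delta_0$, let $u_0\in L^2$, and suppose $\|\tilde u\|_{L^q(I)}\le L$. Put
\[
e(t)=\tilde u(t)-U(t,t_0)u_0+i\int_{t_0}^tU(t,s)F(\tilde u(s))\,ds.
\]
If $\|e\|_{L^q(I)}\le\eps\le\eps_0(L)$, then the solution $u$ with $u(t_0)=u_0$ exists on $I$, and $\|u-\tilde u\|_{L^q(I)}\le C(L)\eps$.
\end{prop}

\begin{proof}
We argue forward in time; the other direction is the same. As long as $u$ exists, $z=u-\tilde u$ satisfies
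\[
\|z\|_{L^q([t_0,t])}\le\eps+C\bigl\|(|\tilde u|^{4/d}+|z|^{4/d})z\bigr\|_{L^{q'}([t_0,t])}.
\]
Divide the interval at times $t_0<t_1<\cdots$ into $O(1+L^q)$ pieces, on each of which the $L^q$ norm of $\tilde u$ is below a small constant. If $\eps_0$ is small, H\"older's inequality and a continuity argument give
\[
\|z\|_{L^q([t_0,t_{j+1}])}\le C\eps+C(L)\|z\|_{L^q([t_0,t_j])}.
\]
Induction on $j$ proves the bound, and Proposition~\ref{p:lwp} then gives existence on $I$.
\end{proof}

\section{A refined dispersive estimate}\label{s:disp}

In this section the Hamiltonian is normalized, and $Ug$ denotes the function $U(t,0)g(x)$. Unitarity and \eqref{e:disp} give
\begin{equation}\label{e:trivial}
\|Ug\|_{L^4([1,2])}^2\lesssim\|g\|_2\|g\|_1.
\end{equation}
We prove that this can be nearly sharp only if $g$ concentrates on a unit cube.

\begin{prop}\label{p:refined}
Let $\kappa=2\cdot5^{-d}/(d+2)$. Uniformly over normalized Hamiltonians and $g\in L^1\cap L^2$,
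\[
\|Ug\|_{L^4([1,2])}^2\lesssim\|g\|_2\,\|g\|_1^{1-\kappa}\Bigl(\sup_{y\in\Z^d}\|g\|_{L^1(\square_y)}\Bigr)^{\kappa}.
\]
\end{prop}

For $y\in\Z^d$ and $Y\subset\Z^d$ write
\[
g_y=g1_{\square_y},\qquad g_Y=\sum_{y\in Y}g_y,\qquad m_y=\|g_y\|_1,\qquad m(Y)=\sum_{y\in Y}m_y.
\]
For $t\in[\frac12,3]$ set
\[
\Phi_y(t,x)=S(t,0,x,y),\qquad v_y(t,x)=\nabla\Phi_y(t,x)-A(t,x).
\]
Thus $v_y(t,x)$ is the velocity with which a particle released from $y$ at time $0$ arrives at $(t,x)$. Its spatial derivatives of positive order are uniformly bounded. By \eqref{e:phase} and \eqref{e:small}, the vectors $z_y=-t\,v_y(t,x)$ satisfy
\begin{equation}\label{e:bilip}
|z_y-z_{y'}-(y-y')|\le\gamma|y-y'|.
\end{equation}

\subsection{Reduction to rectangles}
The weight
\[
\Theta(w,w')=\Bigl(1+\frac{|w\cdot w'|}{1+|w|+|w'|}\Bigr)^{-1}
\]
is small unless the shorter of the two vectors lies near the hyperplane orthogonal to the longer one.

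\begin{lma}\label{l:rect}
For every finite $Y\subset\Z^d$,
\[
\|Ug_Y\|_{L^4([1,2])}^4\lesssim\|g\|_2^2\ \sup_{t,x,y_1}\ \sum_{y_2,y_4\in Y}m_{y_2}m_{y_4}\,\Theta(v_{y_2}-v_{y_1},\,v_{y_4}-v_{y_1}),
\]
where the supremum is over $t\in[\frac12,3]$, $x\in\R^d$, and $y_1\in Y$.
\end{lma}

\begin{proof}
\emph{The amplitudes.} Write $Ug_y=e^{i\Phi_y}b_y$, so that
\[
b_y(t,x)=(2\pi it)^{-d/2}\int e^{i[S(t,0,x,y')-S(t,0,x,y)]}a(t,0,x,y')g_y(y')\,dy'.
\]
For $|y'-y|\lesssim1$, the $x$-gradient of this phase is bounded together with all its derivatives in $(x,y')$. Insert a smooth cutoff in $y'-y$ equal to $1$ on $\square_0$, and differentiate. We find that $e^{i\Phi_y}\partial_x^\alpha b_y$ is obtained from $g_y$ by an operator with phase $S(t,0,x,y')$ and with an amplitude all of whose derivatives are bounded uniformly in $t$ and $y$. By direct estimation and by Theorem~\ref{t:AF}, the function $b_y^*=\sum_{|\alpha|\le d+5}|\partial_x^\alpha b_y|$ therefore obeys
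\begin{equation}\label{e:b}
\|b_y^*(t)\|_\infty\lesssim m_y,\qquad\|b_y^*(t)\|_2\lesssim\|g_y\|_2\qquad(\tfrac12\le t\le3).
\end{equation}
The Schr\"odinger equation and \eqref{e:HJ} give
\begin{equation}\label{e:transport}
(\partial_t+v_y\cdot\nabla)b_y=\tfrac i2\Delta b_y-\tfrac12(\dv v_y)b_y.
\end{equation}

\emph{The phase.} Fix $\chi\in C_c^\infty((\frac12,3))$ with $\chi\ge1_{[1,2]}$. Then $\iint\chi|Ug_Y|^4$ is the sum over $y_1,\dots,y_4\in Y$ of
\[
\mathcal I=\iint\chi(t)e^{i\Phi}\beta\,dx\,dt,\qquad
\Phi=\Phi_1-\Phi_2+\Phi_3-\Phi_4,\qquad\beta=b_1\bar b_2b_3\bar b_4,
\]
where a subscript $j$ stands for $y_j$. Put
\[
w_j=v_j-v_1=\nabla(\Phi_j-\Phi_1),\qquad L=\partial_t+v_1\cdot\nabla,\qquad D=1+\max_j|y_j-y_1|.
\]
The number $D$ is a constant, and by \eqref{e:bilip} it is comparable to $1+\max_j|w_j|$ at every point. The potential $V$ cancels when we subtract two copies of \eqref{e:HJ}, and we obtain
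\begin{equation}\label{e:LPhi}
L(\Phi_j-\Phi_1)=-\tfrac12\bigl(|v_j|^2-|v_1|^2\bigr)+v_1\cdot w_j=-\tfrac12|w_j|^2.
\end{equation}
Hence
\begin{equation}\label{e:nuOmega}
\nu:=\nabla\Phi=w_3-w_2-w_4,\qquad\Omega:=L\Phi=\tfrac12\bigl(|w_2|^2-|w_3|^2+|w_4|^2\bigr).
\end{equation}
Differentiating \eqref{e:LPhi} in $x_k$ shows that the $k$-th component of $Lw_j$ is $-w_j\cdot\partial_kv_j$. It follows that
\[
|\partial_x^\alpha\Omega|\lesssim D\quad(|\alpha|\ge1),\qquad|\partial_x^\alpha L\Omega|\lesssim D^2\quad(|\alpha|\ge0).
\]
Also $Lb_j=(\partial_t+v_j\cdot\nabla)b_j-w_j\cdot\nabla b_j$. With $\beta^*=b_1^*b_2^*b_3^*b_4^*$, equation \eqref{e:transport} thus gives
\[
|\partial_x^\alpha\beta|\lesssim\beta^*,\qquad|\partial_x^\alpha L\beta|\lesssim D\beta^*\qquad(|\alpha|\le d+3).
\]

\emph{Integration by parts.} Using $e^{i\Phi}=(D+i\Omega)^{-1}(D+L)e^{i\Phi}$ once, we get
\[
\mathcal I=\iint e^{i\Phi}\beta_1\,dx\,dt,\qquad\beta_1=(D-L-\dv v_1)\frac{\chi\beta}{D+i\Omega}.
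\]
There is no boundary term at spatial infinity, because $\beta^*$ is integrable and $v_1$ grows at most linearly. The preceding bounds give
\[
|\partial_x^\alpha\beta_1|\lesssim\frac{D}{D+|\Omega|}\,\beta^*\qquad(|\alpha|\le d+3).
\]
Next use $e^{i\Phi}=\langle\nu\rangle^{-2}(1-i\nu\cdot\nabla)e^{i\Phi}$ a total of $d+3$ times. As the spatial derivatives of $\nu$ are bounded,
\begin{equation}\label{e:I}
|\mathcal I|\lesssim\int_{1/2}^3\int\langle\nu\rangle^{-d-3}\frac{D}{D+|\Omega|}\,\beta^*\,dx\,dt.
\end{equation}

\emph{Summation.} Let $(w,w')$ be either of the pairs
\[
(v_2-v_1,\,v_4-v_1)=(w_2,w_4),\qquad(v_2-v_3,\,v_4-v_3)=(-w_4-\nu,\,-w_2-\nu).
\]
In both cases \eqref{e:nuOmega} gives $w\cdot w'=-\Omega+O(|\nu|D)$ and $D\lesssim\langle\nu\rangle(1+|w|+|w'|)$. Therefore
\[
\frac D{D+|\Omega|}\lesssim\langle\nu\rangle^2\,\Theta(w,w').
\]
By \eqref{e:b}, $\beta^*\lesssim m_2m_4[(b_1^*)^2+(b_3^*)^2]$. The integrand in \eqref{e:I} is thus at most a constant times
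\[
\langle\nu\rangle^{-d-1}\,(b_1^*)^2\,m_2m_4\,\Theta(v_2-v_1,\,v_4-v_1)
\]
plus the same expression with the indices $1$ and $3$ interchanged. By symmetry it suffices to sum the first. For fixed $(t,x)$ the points $v_y$ are uniformly separated by \eqref{e:bilip}, so $\sum_{y_3}\langle\nu\rangle^{-d-1}\lesssim1$. The sum over $y_2$ and $y_4$ is bounded by the supremum in the statement. Finally, $\sum_{y_1}\|b_{y_1}^*(t)\|_2^2\lesssim\|g\|_2^2$ by \eqref{e:b}.
\end{proof}

\subsection{Induction on dimension}
Fix $R\ge1$, and let $\gamma_k=10^{-k-1}$ for $0\le k\le d$. Note that $\gamma\le\gamma_k$.

\begin{define}
A set $Y\subset\Z^d$ is \emph{$k$-flat} if there is a $k$-dimensional linear subspace $\Pi\subset\R^d$ such that
\[
\dist(y-y',\Pi)\le\gamma_k\bigl(|y-y'|+R\bigr)\quad\text{for all }y,y'\in Y.
\]
\end{define}

Subsets of $k$-flat sets are $k$-flat. Every set is $d$-flat, and a $0$-flat set has diameter at most $R/9$. A set of diameter at most $\gamma R$ is $k$-flat for every $k$.

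\begin{lma}\label{l:flat}
Let $1\le k\le d$, and let $Y$ be finite and $k$-flat with $m(Y)\le1$. Suppose that $m(Z)\le\eta$ for every $(k-1)$-flat $Z\subset Y$. Then
\[
\|Ug_Y\|_{L^4([1,2])}^4\lesssim(\eta+R^{-1})\|g\|_2^2.
\]
\end{lma}

\begin{proof}
Fix $t,x,y_1$. We must bound the sum in Lemma~\ref{l:rect} by $O(\eta+R^{-1})$. Write $w=v_{y_2}-v_{y_1}$ and $w'=v_{y_4}-v_{y_1}$. By symmetry we may restrict to the pairs with $|w'|\le|w|$.

The points $y_2\in Y$ with $|y_2-y_1|<R$ can be divided into $O(1)$ sets of diameter at most $\gamma R$. These points therefore contribute $O(\eta)$.

Now fix $y_2\in Y$ with $|y_2-y_1|\ge R$. Let $e$ be the unit vector in the direction of $z_{y_2}-z_{y_1}=-tw$, and let $e'$ be its orthogonal projection onto the subspace $\Pi$ associated with $Y$. By flatness and \eqref{e:bilip},
\[
|e-e'|\le\frac{2\gamma_k+\gamma}{1-\gamma}\le4\gamma_k,\qquad|e'|\ge1-4\gamma_k\ge\tfrac9{10}.
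\]
We claim that the slab
\[
Z=\bigl\{y\in Y:\ |(z_y-z_{y_1})\cdot e|\le\gamma R/2\bigr\}
\]
is $(k-1)$-flat with respect to $\Pi'=\Pi\cap(e')^\perp$. Indeed, let $y,y'\in Z$ and $p=y-y'$. Then $|p\cdot e|\le\gamma(|p|+R)$ by \eqref{e:bilip}, so $|p\cdot e'|\le5\gamma_k(|p|+R)$. Hence
\[
\dist(p,\Pi')\le\dist(p,\Pi)+\frac{|p\cdot e'|}{|e'|}\le10\gamma_k(|p|+R)=\gamma_{k-1}(|p|+R).
\]
This proves the claim, and so $m(Z)\le\eta$.

If $y_4\in Y\setminus Z$, then $|w\cdot w'|\gtrsim R|w|$. Also $1+|w|+|w'|\lesssim|w|$, since $|w|\gtrsim R\ge1$. Thus $\Theta(w,w')\lesssim R^{-1}$. Altogether the sum over $y_4$ is $O(\eta+R^{-1})$, and it remains to sum against $m_{y_2}$.
\end{proof}

\begin{rmk}
Ellipticity enters here: the hyperplane orthogonal to a vector of $\Pi$ cuts $\Pi$ transversally. This is false for a null vector of an indefinite form. It was observed in \cite{JKV} that any proof in higher dimensions must distinguish between the two cases.
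\end{rmk}

\begin{proof}[Proof of Proposition~\ref{p:refined}]
By \eqref{e:trivial} and homogeneity we may assume that $g$ has compact support and $\|g\|_1=1$. Only the finitely many indices with $m_y\ne0$ need be considered. Let $\rho=\max_ym_y\le1$, take $R=\rho^{-1/(d+2)}$, and set
\[
N_k=\|g\|_2^{-1/2}\max\bigl\{\|Ug_Y\|_{L^4([1,2])}:\ Y\text{ is $k$-flat}\bigr\}.
\]
A $0$-flat set has $m(Y)\lesssim R^d\rho=R^{-2}$. Hence $N_0\lesssim R^{-1}$ by \eqref{e:trivial}.

Let $k\ge1$, let $Y$ be $k$-flat, and let $\eta\ge R^{-1}$. Remove from $Y$, one after another, $(k-1)$-flat subsets $Z$ with $m(Z)>\eta$. After at most $\eta^{-1}$ steps no such subset is left, and Lemma~\ref{l:flat} applies to what remains. By the triangle inequality,
\[
N_k\le\eta^{-1}N_{k-1}+C\eta^{1/4}.
\]
Choosing $\eta=R^{-4\cdot5^{-k}}$, we obtain $N_k\lesssim R^{-5^{-k}}$ by induction. In particular $N_d^2\lesssim\rho^\kappa$, which is the assertion.
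\end{proof}

\section{Concentration compactness}\label{s:cc}

\subsection{The inverse Strichartz theorem}

\begin{proof}[Proof of Theorem~\ref{t:inv}]
After subdividing, we may assume $|I|\le\delta_0$. Normalize $\|u\|_{L^\infty_tL^2_x}+\|f\|_{L^{q'}}=1$, and let $\eps=\|u\|_{L^q(I)}$. Then $\eps\lesssim1$, and we may assume $\eps>0$. In this proof $X\lessapprox Y$ means that $X\lesssim\eps^{-C}Y$ for some $C=C(d)$. We must show that $[u]_I\gtrapprox1$.

For $g\in L^{q'}(I)$ define
\[
\cQ(g)=\iint_{s<t}\bigl|\langle U(t,s)g(s),g(t)\rangle\bigr|\,ds\,dt.
\]
For any interval $J\subset I$ and any $t_*\in I$, expanding the square gives $\|\int_JU(t_*,s)g(s)\,ds\|_2^2\le2\cQ(g)$. By Lemma~\ref{l:pieces}, for every integer $K\ge1$,
\begin{equation}\label{e:dual}
\Bigl|\iint u\bar g\Bigr|\lesssim K\cQ(g)^{1/2}+K^{-\frac2{d+2}}\|g\|_{L^{q'}}.
\end{equation}
Choosing a sufficiently large $K\lessapprox1$, we see that
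\begin{equation}\label{e:principle}
\|g\|_{L^{q'}}\lessapprox1\quad\text{and}\quad\Bigl|\iint u\bar g\Bigr|\gtrapprox1\qquad\text{imply}\qquad\cQ(g)\gtrapprox1.
\end{equation}

\emph{Step 1: a length scale.} This step follows \cite[Section 3]{JKV}, which uses an argument of Hedberg \cite{He}. Take $g=|u|^{q-2}u$ in \eqref{e:principle}. Let
\[
P(t)=1_I(t)\|u(t)\|_q^{q-1},\qquad\Lambda=\sup_J|J|^{-1/q}\int_JP,
\]
where it suffices to take the supremum over intervals $J\subset I$. If $\mathcal M$ is the Hardy--Littlewood maximal operator, a dyadic decomposition gives, for each $r>0$,
\[
\int|t-s|^{-2/q}P(s)\,ds\lesssim r^{1-2/q}\mathcal MP(t)+r^{-1/q}\Lambda.
\]
For $r=(\Lambda/\mathcal MP(t))^{q'}$ the right side is $2\Lambda^{2-q'}\mathcal MP(t)^{q'-1}$. By \eqref{e:disp} and the maximal inequality,
\[
1\lessapprox\cQ(g)\lesssim\iint\frac{P(s)P(t)}{|t-s|^{2/q}}\,ds\,dt\lesssim\Lambda^{2-q'}\|P\|_{L^{q'}(\R)}^{q'}\lesssim\Lambda^{2-q'}.
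\]
So some compact $J\subset I$ has $|J|^{-1/q}\int_JP\gtrapprox1$. Restrict $u$ to $J$, and rescale as in Section~\ref{s:rescale} so that $J$ becomes $[0,1]$. The Hamiltonian is now normalized, \eqref{e:dual} and \eqref{e:principle} hold on $[0,1]$, and
\begin{equation}\label{e:step1}
\int_0^1\|u(t)\|_q^{q-1}\,dt\gtrapprox1.
\end{equation}
Rescaling does not change $[u]_J$, so it suffices to prove that $[u]_{[0,1]}\gtrapprox1$.

\emph{Step 2: a level set.} Choose an admissible pair $(p,r)$ with $r>q$, so close to $(q,q)$ that $(q-1)r/q\le p$. For $N\ge1$,
\[
\|u(t)1_{|u|>N}\|_q^q\le N^{q-r}\|u(t)\|_r^r,\qquad\|u(t)1_{|u|<1/N}\|_q^q\le N^{2-q}.
\]
By Lemma~\ref{l:str}, these two parts of $u$ contribute $O(N^{-c})$ to \eqref{e:step1}, for some $c=c(d)>0$. We may therefore fix $N\lessapprox1$ so that \eqref{e:step1} also holds for $\tilde u=u1_{1/N\le|u|\le N}$. H\"older's inequality in time then gives
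\begin{equation}\label{e:step2}
\iint|\tilde u|^2\ge N^{2-q}\iint|\tilde u|^q\gtrapprox1.
\end{equation}
Moreover $\|\tilde u(t)\|_2\le1$, $\|\tilde u(t)\|_1\le N$, and $\|\tilde u(t)\|_\infty\le N$.

\emph{Step 3: a position.} Given $\eta\in(0,1)$, call $y\in\Z^d$ \emph{heavy} at time $t$ if $\|\tilde u(t)\|_{L^1(\square_y)}>\eta$. Let $g(t)$ be the restriction of $\tilde u(t)$ to the cubes that are not heavy at time $t$.

Let $s\in[0,1]$ and $0<\ell\le1$. A cube of side $\ell$ meets at most $2^d$ of the $\square_y$. Rescaling about the time $s$ by the factor $\ell$ produces another normalized Hamiltonian, so Proposition~\ref{p:refined} gives
\[
\|U(\cdot,s)g(s)\|_{L^4([s+\ell^2,s+2\ell^2])}\lesssim\ell^{-d}N\eta^{\kappa/2}.
\]
We pair this with $\|g\|_{L^{4/3}([0,1])}\le N$ and sum over dyadic $\ell^2\ge\ell_0^2$. For $t-s\le2\ell_0^2$ we use unitarity instead. The result is that for every $\ell_0\in(0,1)$,
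\[
\cQ(g)\lesssim\ell_0^2+\ell_0^{-d}N^2\eta^{\kappa/2}.
\]
Note that $\|g\|_{L^{q'}}\le N$ and $\iint u\bar g=\iint|g|^2$. In view of \eqref{e:step2}, we can choose first $K\lessapprox1$, then $\ell_0\gtrapprox1$, and finally $\eta\gtrapprox1$, so that \eqref{e:dual} yields
\[
\iint|g|^2\le\frac12\iint|\tilde u|^2.
\]
Let $E\subset[0,1]$ be the set of times at which some index is heavy. Since $g=\tilde u$ outside $E$ and $\|\tilde u(t)\|_2\le1$, we conclude that $|E|\ge\frac12\iint|\tilde u|^2\gtrapprox1$.

\emph{Step 4: a frequency.} For $t\in E$ let $y(t)$ be the first heavy index in a fixed enumeration of $\Z^d$. Fix $\zeta\in C_c^\infty(\R^d)$ with $1_{\square_0}\le\zeta\le1$, and now take
\[
g(t)=1_E(t)\,\zeta(\cdot-y(t))\,u(t).
\]
Then $\|g(t)\|_1+\|g(t)\|_2\lesssim1$ and $\iint u\bar g\ge\eta^2|E|\gtrapprox1$. By \eqref{e:principle}, $\cQ(g)\gtrapprox1$. The integrand of $\cQ(g)$ is at most $1$. Hence there are $s<t$ in $E$ with $t-s\gtrapprox1$ such that
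\[
|\langle u(s),\varphi\rangle|=|\langle U(t,s)g(s),g(t)\rangle|\gtrapprox1,\qquad\varphi:=\zeta(\cdot-y(s))\,U(s,t)g(t).
\]

Let $\xi_0=\nabla_xS(s,t,y(s),y(t))$. By \eqref{e:phase}, $|\nabla_xS(s,t,x,x')-\xi_0|\lessapprox1$ when $|x-y(s)|+|x'-y(t)|\lesssim1$. Theorem~\ref{t:kernel} thus shows that the derivatives of $e^{-i\xi_0\cdot x}\varphi$ of order at most $2d$ are $\lessapprox1$. This function is supported within distance $O(1)$ of $y(s)$. With $\lambda=(t-s)^{1/2}$, integration by parts gives
\[
|\langle\psi_{\lambda,x_1,\xi_1},\varphi\rangle|\lessapprox\langle x_1-y(s)\rangle^{-2d}\langle\xi_1-\xi_0\rangle^{-2d}.
\]
Since $[s,s+\lambda^2]\subset[0,1]$, the resolution of the identity by wavepackets yields
\[
1\lessapprox|\langle u(s),\varphi\rangle|
=(2\pi)^{-d}\Bigl|\iint\langle u(s),\psi_{\lambda,x_1,\xi_1}\rangle\langle\psi_{\lambda,x_1,\xi_1},\varphi\rangle\,dx_1\,d\xi_1\Bigr|
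\lessapprox[u]_{[0,1]}.\qedhere
\]
\end{proof}

\subsection{Convergence of linear propagators}
We return to the original Hamiltonian.

\begin{define}
A \emph{frame} is a sequence $(t_n,x_n,\xi_n,\lambda_n)\in I_0\times\R^d\times\R^d\times(0,\infty)$ with $\lambda_n\to0$. No restriction is placed on $x_n$ or $\xi_n$.
\end{define}

Given a frame, let $(X_n,\Xi_n)$ be the trajectory through $(x_n,\xi_n)$ at time $t_n$. Let $\sigma_n$ be as in \eqref{e:gen}, with $\sigma_n(t_n)=0$. Writing $t=t_n+\lambda_n^2\tau$, define the unitary operators
\[
G_n(\tau)\phi(x)=\lambda_n^{-\frac d2}e^{i[\sigma_n(t)+\Xi_n(t)\cdot(x-X_n(t))]}\phi\Bigl(\frac{x-X_n(t)}{\lambda_n}\Bigr).
\]
They combine a dilation with the generalized Galilean transformation used in \cite{JKV}. Note that $G_n(0)\psi=\psi_{\lambda_n,x_n,\xi_n}$. Put
\[
U_n(\tau,\tau')=G_n(\tau)^{-1}U(t,t')G_n(\tau'),\qquad
U_\infty(\tau,\tau')=e^{i(\tau-\tau')\Delta/2},\qquad
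T_n=\{\tau:\lambda_n^2|\tau|\le\delta_0/2\}.
\]

Viewing a function $u$ \emph{in the frame} means replacing it by $\tau\mapsto G_n(\tau)^{-1}u(t)$. This preserves all admissible norms. Since $F(G_n\phi)=\lambda_n^{-2}G_nF(\phi)$, it turns \eqref{e:nls} into
\begin{equation}\label{e:framed}
u(\tau)=U_n(\tau,0)u(0)-i\int_0^\tau U_n(\tau,s)F(u(s))\,ds.
\end{equation}
The estimates \eqref{e:disp}, Lemmas~\ref{l:str} and \ref{l:pieces}, and the results of Section~\ref{s:local} hold for $U_n$ on $T_n$, with constants independent of $n$.

\begin{prop}\label{p:conv}
For every frame the following statements hold.
\begin{enumerate}
\item[(a)] For all $\tau,\tau'\in\R$, $U_n(\tau,\tau')\to U_\infty(\tau,\tau')$ strongly on $L^2$.
\item[(b)] If $\phi\in L^2$ and $\tau_0\in\R$, then $\|(U_n-U_\infty)(\cdot,\tau_0)\phi\|_{L^q(T_n)}\to0$.
\item[(c)] If $f\in L^{q'}(\R\times\R^d)$, then $\|\int_0^\tau(U_n-U_\infty)(\tau,s)f(s)\,ds\|_{L^q(T_n)}\to0$.
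\item[(d)] If $\phi_n\rightharpoonup\phi$ in $L^2$, then $U_n(\cdot,0)\phi_n\to U_\infty(\cdot,0)\phi$ in $L^2_{\mathrm{loc}}(\R\times\R^d)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For distinct $\tau,\tau'\in T_n$, the kernel of $U_n(\tau,\tau')$ is $(2\pi i(\tau-\tau'))^{-d/2}e^{i\Phi_n}a_n$, where
\[
\Phi_n(x,y)=S\bigl(t,t',X_n(t)+\lambda_nx,X_n(t')+\lambda_ny\bigr)-\sigma_n(t)+\sigma_n(t')-\lambda_n\Xi_n(t)\cdot x+\lambda_n\Xi_n(t')\cdot y.
\]
By \eqref{e:gen}, $\Phi_n$ and its gradient vanish at the origin. Taylor's theorem, \eqref{e:phase}, and \eqref{e:amp} give
\begin{equation}\label{e:kerconv}
\Phi_n=\frac{|x-y|^2}{2(\tau-\tau')}+O\bigl(\lambda_n^2(|x|^2+|y|^2)\bigr),\qquad a_n=1+O(\lambda_n^2|\tau-\tau'|).
\end{equation}
So for $\phi\in C_c(\R^d)$ we have $U_n(\tau,\tau')\phi\to U_\infty(\tau,\tau')\phi$ locally uniformly. All these functions have the same $L^2$ norm, so they converge in $L^2$. Density gives (a).

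(c) For $\phi\in C_c$ and $\tau\ne\tau'$, the functions $U_n(\tau,\tau')\phi$ are also bounded in $L^\infty$, so they converge in $L^q$. By \eqref{e:disp} and density, for every $\phi\in L^{q'}$,
\begin{equation}\label{e:ptwise}
\|(U_n-U_\infty)(\tau,\tau')\phi\|_q\to0,\qquad\|(U_n-U_\infty)(\tau,\tau')\phi\|_q\lesssim|\tau-\tau'|^{-2/q}\|\phi\|_{q'}.
\end{equation}
The function $\tau\mapsto\int|\tau-s|^{-2/q}\|f(s)\|_{q'}\,ds$ is $q$-th power integrable by the Hardy--Littlewood--Sobolev inequality. Thus (c) follows from dominated convergence, applied first in $s$ and then in $\tau$.

(b) For $\phi\in L^2\cap L^{q'}$, dominated convergence and \eqref{e:ptwise} give convergence on the region $|\tau-\tau_0|\ge1$. The Strichartz estimate extends this to all $\phi\in L^2$. To treat the region $|\tau-\tau_0|\le1$, let $\tau_1=\tau_0+2$ and $\phi_1=U_\infty(\tau_1,\tau_0)\phi$. By (a) and Strichartz,
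\[
\|U_n(\cdot,\tau_0)\phi-U_n(\cdot,\tau_1)\phi_1\|_{L^q(T_n)}\to0.
\]
In this region $|\tau-\tau_1|\ge1$, so the case already proved applies to $(\tau_1,\phi_1)$.

(d) By (b) we may assume $\phi=0$. Let $\chi$ be the indicator function of a compact box in spacetime. The operators $\cT_n=\chi U_n(\cdot,0):L^2_x\to L^2_{\tau,x}$ are uniformly bounded, and their adjoints converge strongly by (a). Hence $z_n:=\cT_n\phi_n\rightharpoonup0$.

Now $\cT_n\cT_n^*z(\tau)=\chi(\tau)\int U_n(\tau,\tau')\chi(\tau')z(\tau')\,d\tau'$. For any $\delta>0$, the part of this operator with $|\tau-\tau'|<\delta$ has norm at most $2\delta$. By \eqref{e:kerconv}, the remaining part converges in Hilbert--Schmidt norm to a compact operator. It follows that $\|\cT_n\cT_n^*z_n\|\to0$. Therefore
\[
\|z_n\|^2=\langle\phi_n,\cT_n^*z_n\rangle\le\|\phi_n\|_2\,\langle\cT_n\cT_n^*z_n,z_n\rangle^{1/2}\to0.\qedhere
\]
\end{proof}

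\section{Removing a concentrated bubble}\label{s:remove}

Fix a frame. Throughout this section, $w_n$ solves \eqref{e:framed} on a compact interval $J_n$ with $0\in J_n\subset T_n$, and
\begin{equation}\label{e:wn}
w_n(0)\rightharpoonup0\text{ in }L^2,\qquad\sup_nS_{J_n}(w_n)<\infty.
\end{equation}
In particular the masses $M(w_n)$ are bounded. We first show that these solutions remain invisible in the frame.

\begin{lma}\label{l:vanish}
We have $1_{J_n}w_n\to0$ in $L^p_{\mathrm{loc}}(\R\times\R^d)$ for every $0<p<q$.
\end{lma}

\begin{proof}
By H\"older's inequality and the $L^q$ bound, it suffices to treat $p=2$. We show that every subsequence has a further subsequence tending to zero.

By Lemma~\ref{l:pieces}, $1_{J_n}w_n$ is within $O(K^{-2/(d+2)})$ in $L^q$ of a function
\[
\sum_{k=1}^K1_{J_{n,k}}(\tau)\,U_n(\tau,0)\phi_{n,k},
\]
where the $J_{n,k}$ are intervals and the $\phi_{n,k}$ are bounded in $L^2$. For fixed $K$, pass to a subsequence along which the $\phi_{n,k}$ converge weakly and the endpoints of the $J_{n,k}$ converge in $[-\infty,\infty]$. Then the sum converges in $L^2_{\mathrm{loc}}$ by Proposition~\ref{p:conv}(d). A diagonal argument in $K$ yields a subsequence along which $1_{J_n}w_n\to w$ in $L^2_{\mathrm{loc}}$ and almost everywhere.

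We may also assume that the endpoints of $J_n$ converge. Let $J$ be the open interval between their limits. Then $w\in L^q$, $w$ vanishes for $\tau\notin J$, and $1_{J_n}F(w_n)\rightharpoonup F(w)$ in $L^{q'}$. For $\tau\in J$, $\phi\in L^2$, and large $n$,
\[
\langle w_n(\tau),\phi\rangle=\langle w_n(0),U_n(0,\tau)\phi\rangle-i\int_0^\tau\langle F(w_n(s)),U_n(s,\tau)\phi\rangle\,ds.
\]
Parts (a) and (b) of Proposition~\ref{p:conv} allow us to pass to the limit. We find that for almost every $\tau\in J$,
\[
w(\tau)=-i\int_0^\tau U_\infty(\tau,s)F(w(s))\,ds.
\]
By Strichartz, the $L^q$ norm $N(\tau)$ of $w$ between the times $0$ and $\tau$ satisfies $N(\tau)\lesssim N(\tau)^{1+4/d}$. Since $N$ is continuous and $N(0)=0$, it vanishes identically.
\end{proof}

\begin{prop}[Decoupling]\label{p:decouple}
Let $v$ solve \eqref{e:free} on an interval $J_\infty$ containing every $J_n$, with $v(0)=\phi\in L^2$ and $S_{J_\infty}(v)<\infty$. Then for large $n$ the solution $u_n$ of \eqref{e:framed} with $u_n(0)=\phi+w_n(0)$ exists on $J_n$, and
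\[
\|u_n-v-w_n\|_{L^q(J_n)}\to0.
\]
\end{prop}

\begin{proof}
We apply Proposition~\ref{p:stab} to $\tilde u=v+w_n$, which is bounded in $L^q(J_n)$. The error is
\begin{align*}
e_n(\tau)={}&(U_\infty-U_n)(\tau,0)\phi-i\int_0^\tau(U_\infty-U_n)(\tau,s)F(v)\,ds\\
&+i\int_0^\tau U_n(\tau,s)\bigl[F(v+w_n)-F(v)-F(w_n)\bigr]\,ds.
\end{align*}
The first two terms tend to zero in $L^q(J_n)$ by Proposition~\ref{p:conv}(b) and (c). For the third we use Strichartz and the pointwise bound
\[
|F(v+w_n)-F(v)-F(w_n)|\lesssim|v||w_n|^{4/d}+|v|^{4/d}|w_n|.
\]
We must show that the right side tends to zero in $L^{q'}(J_n)$. By H\"older's inequality and approximation in $L^q$, we may replace $v$ by a bounded function with compact support in spacetime. The claim then follows from Lemma~\ref{l:vanish}, since both $q'$ and $4q'/d$ are less than $q$.
\end{proof}

\section{Profiles of blowup sequences}\label{s:blowup}

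\begin{define}
A \emph{blowup sequence} consists of solutions $u_n$ of \eqref{e:nls} on compact intervals $I_n\subset I_0$ such that
\[
\sup_nM(u_n)<\infty,\qquad|I_n|\to0,\qquad S_{I_n}(u_n)\to\infty.
\]
A function $\phi\in L^2$ is a \emph{profile} of this sequence if, along a subsequence, there is a frame with
\[
[t_n,t_n+\lambda_n^2]\subset I_n,\qquad\sup_nS_{[t_n,t_n+\lambda_n^2]}(u_n)<\infty,\qquad G_n(0)^{-1}u_n(t_n)\rightharpoonup\phi.
\]
We say that $\phi$ \emph{scatters} if the solution of \eqref{e:free} with $v(0)=\phi$ is global and $S_\R(v)<\infty$.
\end{define}

Both nonlinear theorems follow from the next statement, which does not depend on Theorem~\ref{t:dodson}.

\begin{prop}\label{p:bad}
Every blowup sequence has a profile that does not scatter.
\end{prop}

\begin{lma}\label{l:exist}
For each $M$ there is $c(M)>0$ such that every blowup sequence with $\limsup M(u_n)\le M$ has a profile with $M(\phi)\ge c(M)$.
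\end{lma}

\begin{proof}
For large $n$, choose a compact interval $I_n'\subset I_n$ with $S_{I_n'}(u_n)=1$. Then $\|F(u_n)\|_{L^{q'}(I_n')}=1$. Theorem~\ref{t:inv} provides parameters with $[t_n,t_n+\lambda_n^2]\subset I_n'$ and
\[
|\langle u_n(t_n),\psi_{\lambda_n,x_n,\xi_n}\rangle|^2\ge c(M).
\]
They form a frame, because $\lambda_n^2\le|I_n|\to0$. Any weak limit point $\phi$ of $G_n(0)^{-1}u_n(t_n)$ is a profile, and $M(\phi)\ge|\langle\phi,\psi\rangle|^2\ge c(M)$.
\end{proof}

\begin{lma}\label{l:descent}
Let $\phi$ be a scattering profile of a blowup sequence $(u_n)$. Then there is a blowup sequence $(u_k')$ with
\[
\limsup_kM(u_k')\le\limsup_nM(u_n)-M(\phi),
\]
such that every profile of $(u_k')$ is a profile of $(u_n)$.
\end{lma}

\begin{proof}
Pass to the subsequence associated with $\phi$, and view everything in its frame. For large $n$ the interval $I_n$ becomes an interval $\tilde I_n$ with $0\in\tilde I_n\subset T_n$. Let $v$ be the solution of \eqref{e:free} with $v(0)=\phi$. Let $w_n$ be the maximal solution of \eqref{e:framed} with $w_n(0)=u_n(0)-\phi$. Since $w_n(0)\rightharpoonup0$,
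\[
M(w_n)=M(u_n)-M(\phi)+o(1).
\]

Fix an integer $k\ge1$. We claim that for all large $n$ there is a compact interval $J_n$ with $0\in J_n\subset\tilde I_n$ on which $w_n$ exists and $S_{J_n}(w_n)=k^2$. If not, Proposition~\ref{p:lwp} shows that along a subsequence $w_n$ exists on all of $\tilde I_n$, with $S_{\tilde I_n}(w_n)\le k^2$. Then $S_{\tilde I_n}(u_n)$ is bounded along this subsequence by Proposition~\ref{p:decouple}, a contradiction.

Now apply Proposition~\ref{p:decouple} on these intervals, and choose $n_k>n_{k-1}$ with
\[
\|u_{n_k}-v-w_{n_k}\|_{L^q(J_{n_k})}\le1/k.
\]
Divide $J_{n_k}$ into $k$ intervals $J$ with $S_J(w_{n_k})=k$. One of them has $S_J(v)\le S_\R(v)/k$. Returning to the original variables, call this interval $I_k'$, and let $u_k'$ be the solution corresponding to $w_{n_k}$. Then
\begin{equation}\label{e:close}
I_k'\subset I_{n_k},\qquad S_{I_k'}(u_k')=k,\qquad\|u_{n_k}-u_k'\|_{L^q(I_k')}\to0.
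\end{equation}
Thus $(u_k')$ is a blowup sequence with the required bound on its mass.

Finally, let $\phi'$ be a profile of $(u_k')$. Pass to the associated subsequence, and view both $u_k'$ and $u_{n_k}$ in the frame of $\phi'$, whose propagators we denote by $U_k$. Both functions are solutions on $[0,1]$. By \eqref{e:close} and the definition of a profile, they are bounded in $L^q([0,1])$ and their difference tends to zero there. Subtracting their Duhamel formulas, we find that
\[
U_k(\cdot,0)\bigl(u_{n_k}(0)-u_k'(0)\bigr)\to0\quad\text{in }L^q([0,1]).
\]
By Proposition~\ref{p:conv}(d), every weak limit point of $u_{n_k}(0)-u_k'(0)$ is zero. Hence $u_{n_k}(0)\rightharpoonup\phi'$, and $\phi'$ is a profile of $(u_n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bad}]
Suppose that all profiles of a blowup sequence $(u_n)$ scatter, and let $M=\limsup M(u_n)$. Lemmas~\ref{l:exist} and \ref{l:descent} produce a blowup sequence of limiting mass at most $M-c(M)$, all of whose profiles again scatter. Repeating this $j$ times gives a blowup sequence of limiting mass at most $M-jc(M)$. For large $j$ this is impossible.
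\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The interval $I_0$ is arbitrary. By Proposition~\ref{p:lwp}, it therefore suffices to bound $S_J(u)$ uniformly over all compact intervals $J\subset I_0$ and all solutions $u$ on $J$ with $M(u)\le M$.

If there is no such bound, choose solutions $u_n$ of mass at most $M$ with $S_{J_n}(u_n)\ge n^2$. Divide $J_n$ into $n$ intervals of equal length. One of these, $I_n$, has $S_{I_n}(u_n)\ge n$, so we obtain a blowup sequence. All its profiles have mass at most $M$, and so they scatter by Theorem~\ref{t:dodson}. This contradicts Proposition~\ref{p:bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:conc}]
Take $I_0=[0,T]$. By Proposition~\ref{p:lwp}, for large $n$ there are compact intervals $I_n\subset[T-\frac1n,T)$ with $S_{I_n}(u)\ge n$. The restrictions of $u$ to these intervals form a blowup sequence. Let $\phi$ be a profile that does not scatter. Then $M(\phi)\ge M(Q)$ by Theorem~\ref{t:dodson}. The frame of $\phi$ satisfies $t_n\to T$ and $\lambda_n^2\le T-t_n$. For each fixed $R$, weak lower semicontinuity gives
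\[
\liminf_{n\to\infty}\int_{|x-x_n|\le R\lambda_n}|u(t_n,x)|^2\,dx\ge\int_{|x|\le R}|\phi|^2\,dx.
\]
Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{rmk}
When $\mu=-1$, the bound \eqref{e:bound} fails at $M=M(Q)$ for all $A$ and $V$. To see this, take any frame with $t_n=0$. Apply Proposition~\ref{p:decouple} with $w_n=0$, $v=e^{i\tau}Q$, and $J_n=J_\infty=[0,L]$. The solutions with data $G_n(0)Q$ have mass $M(Q)$ and satisfy $S_{[0,L\lambda_n^2]}(u_n)\to L\|Q\|_q^q$. Here $L$ is arbitrary.
\end{rmk}

Because the bound \eqref{e:bound} depends on the data only through their mass, rough potentials can be added by perturbation.

\begin{cor}\label{c:rough}
Let $W$ be a finite sum of real functions $W_j\in L^{p_j}_{t,\mathrm{loc}}L^{r_j}_x$, where
\[
\frac1{p_j}+\frac d{2r_j}=1,\qquad1\le p_j<\infty,\qquad1<r_j\le\infty.
\]
Let $\mathcal X$ be the intersection of $C_tL^2_x$, $L^q_{t,x}$, and the spaces $\mathcal X_j=L^{4r_j/d}_tL^{2r_j/(r_j-1)}_x$. Then Theorem~\ref{t:main} holds with $V$ replaced by $V+W$, for solutions that belong to $\mathcal X$ locally in time.
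\end{cor}

\begin{proof}
The exponents of $\mathcal X_j$ are admissible. On an interval $J$, multiplication by $W_j$ maps $\mathcal X_j$ to the space with the dual exponents, with norm at most $\|W_j\|_{L^{p_j}_tL^{r_j}_x(J\times\R^d)}$. Let $\eps(J)$ be the sum of these norms; it is uniformly small on short subintervals of $I_0$. Hence Proposition~\ref{p:lwp} remains valid in $\mathcal X$.

Let $|J|\le\delta_0$. Given a solution $u$, let $\tilde u$ be the solution with $W=0$ that agrees with $u$ at an endpoint of $J$. By Theorem~\ref{t:main} and Strichartz, $\|\tilde u\|_{\mathcal X(J)}\le C(M)$. On subintervals containing that endpoint, $z=u-\tilde u$ satisfies
\[
\|z\|_{\mathcal X}\lesssim\eps(J)\bigl(\|\tilde u\|_{\mathcal X}+\|z\|_{\mathcal X}\bigr)+\bigl\|(|\tilde u|^{4/d}+|z|^{4/d})z\bigr\|_{L^{q'}}.
\]
If $\eps(J)$ is small in terms of $M$, the argument of Proposition~\ref{p:stab} shows that $u$ exists on $J$ and $\|z\|_{\mathcal X(J)}\le1$. Finitely many such intervals cover $I_0$, and conservation of mass allows us to iterate.
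\end{proof}

The corollary applies to Coulomb potentials with fixed or moving centers when $d\ge2$. It also applies to every $V=V(x)$ with $\nabla^2V\in L^\infty$. Indeed, the convolution of such a $V$ with an even mollifier satisfies \eqref{e:hypV} and differs from $V$ by a bounded function.

\begin{thebibliography}{99}

\bibitem{AF} K.~Asada and D.~Fujiwara. On some oscillatory integral transformations in $L^2(\R^n)$. \emph{Japan. J. Math.} 4 (1978).

\bibitem{BV} P.~B\'egout and A.~Vargas. Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation. \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{B93} J.~Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. \emph{Geom. Funct. Anal.} 3 (1993).

\bibitem{B98} J.~Bourgain. Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity. \emph{Internat. Math. Res. Notices} (1998).

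\bibitem{B99} J.~Bourgain. Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case. \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{C02} R.~Carles. Critical nonlinear Schr\"odinger equations with and without harmonic potential. \emph{Math. Models Methods Appl. Sci.} 12 (2002).

\bibitem{C11} R.~Carles. Nonlinear Schr\"odinger equation with time dependent potential. \emph{Commun. Math. Sci.} 9 (2011).

\bibitem{CK} R.~Carles and S.~Keraani. On the role of quadratic oscillations in nonlinear Schr\"odinger equations. II. The $L^2$-critical case. \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{CW} T.~Cazenave and F.~B. Weissler. Some remarks on the nonlinear Schr\"odinger equation in the critical case. In \emph{Lecture Notes in Math.} 1394, Springer, 1989.

\bibitem{ChK} M.~Christ and A.~Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.} 179 (2001).

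\bibitem{D3} B.~Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$. \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{Df} B.~Dodson. Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state. \emph{Adv. Math.} 285 (2015).

\bibitem{D1} B.~Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=1$. \emph{Amer. J. Math.} 138 (2016).

\bibitem{D2} B.~Dodson. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$. \emph{Duke Math. J.} 165 (2016).

\bibitem{F79} D.~Fujiwara. A construction of the fundamental solution for the Schr\"odinger equation. \emph{J. Analyse Math.} 35 (1979).

\bibitem{F80} D.~Fujiwara. Remarks on convergence of the Feynman path integrals. \emph{Duke Math. J.} 47 (1980).

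\bibitem{He} L.~I. Hedberg. On certain convolution inequalities. \emph{Proc. Amer. Math. Soc.} 36 (1972).

\bibitem{J16} C.~Jao. The energy-critical quantum harmonic oscillator. \emph{Comm. Partial Differential Equations} 41 (2016).

\bibitem{J18} C.~Jao. Energy-critical NLS with potentials of quadratic growth. \emph{Discrete Contin. Dyn. Syst.} 38 (2018). arXiv:1411.4950.

\bibitem{J20} C.~Jao. Refined mass-critical Strichartz estimates for Schr\"odinger operators. \emph{Anal. PDE} 13 (2020). arXiv:1708.04697.

\bibitem{JKV} C.~Jao, R.~Killip, and M.~Visan. Mass-critical inverse Strichartz theorems for 1d Schr\"odinger operators. \emph{Rev. Mat. Iberoam.} 35 (2019). arXiv:1509.03592.

\bibitem{KT} M.~Keel and T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120 (1998).

\bibitem{Ke} S.~Keraani. On the blow up phenomenon of the critical nonlinear Schr\"odinger equation. \emph{J. Funct. Anal.} 235 (2006).

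\bibitem{KTV} R.~Killip, T.~Tao, and M.~Visan. The cubic nonlinear Schr\"odinger equation in two dimensions with radial data. \emph{J. Eur. Math. Soc.} 11 (2009).

\bibitem{KVZ08} R.~Killip, M.~Visan, and X.~Zhang. The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher. \emph{Anal. PDE} 1 (2008).

\bibitem{KVZ09} R.~Killip, M.~Visan, and X.~Zhang. Energy-critical NLS with quadratic potentials. \emph{Comm. Partial Differential Equations} 34 (2009).

\bibitem{MV} F.~Merle and L.~Vega. Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D. \emph{Internat. Math. Res. Notices} (1998).

\bibitem{MVV} A.~Moyua, A.~Vargas, and L.~Vega. Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$. \emph{Duke Math. J.} 96 (1999).

\bibitem{Oh} Y.-G. Oh. Cauchy problem and Ehrenfest's law of nonlinear Schr\"odinger equations with potentials. \emph{J. Differential Equations} 81 (1989).

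\bibitem{ST} R.~Schippa and D.~Tataru. Wave packet decompositions and sharp bilinear estimates for rough Hamiltonian flows. arXiv:2509.23551.

\bibitem{T03} T.~Tao. A sharp bilinear restriction estimate for paraboloids. \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{TVZ} T.~Tao, M.~Visan, and X.~Zhang. Global well-posedness and scattering for the defocusing mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions. \emph{Duke Math. J.} 140 (2007).

\bibitem{Y91} K.~Yajima. Schr\"odinger evolution equations with magnetic fields. \emph{J. Analyse Math.} 56 (1991).

\bibitem{Y16} K.~Yajima. Existence and regularity of propagators for multi-particle Schr\"odinger equations in external fields. \emph{Comm. Math. Phys.} 347 (2016). arXiv:1508.05724.

\end{thebibliography}

\end{document}
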